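# Kähler quantization of a cotangent bundle is unique only for Lie groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a compact Lie group, the half-form quantizations of the cotangent bundle in the adapted Kähler polarizations are identified by a flat unitary connection, whose parallel transport is Hall's coherent state transform. We prove the converse for every compact oriented Riemannian manifold on whose phase space these polarizations exist. If the connection is projectively flat, the manifold is locally isometric to a compact Lie group with a bi-invariant metric. This characterization was previously known among symmetric spaces.

## 1. The problem and the theorem

Let $M$ be a compact, connected, oriented, real-analytic Riemannian manifold of dimension $n\ge2$. We assume that its Grauert tube is *entire*: $X=TM$ has a complex structure for which
$$\gamma(a+ib):=b\,\dot\gamma(a)$$
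is holomorphic on $\mathbb C$ for every geodesic $\gamma$. The *adapted polarizations* are the pullbacks of this structure by the maps $v\mapsto\gamma_v(t)$ with $\operatorname{Im}t>0$. So our assumption says exactly that these polarizations exist on all of phase space. It holds for normal homogeneous spaces and for many inhomogeneous manifolds [Ag].

Put $\tau(v)=|v|$ and $\rho=\tau^2$. The Kähler form $i\partial\bar\partial\rho$ is the canonical symplectic form, and integrals over $X$ use Liouville measure. Near $M$, the volume form extends to a holomorphic $n$-form $\Omega$. Let $\kappa$ be the square root of the canonical bundle of $X$ that has a section $\Omega^{1/2}$ near $M$. We identify a function $\phi$ on $M$ with $\phi\,\Omega^{1/2}$.

The half-form corrected Hilbert space at $t=a+is$ is the space $H_s$ of holomorphic sections of $\kappa$ with
$$h_s(\sigma)=\int_X|\sigma|^2w_s<\infty,\qquad w_s=(\pi s)^{-n/2}e^{-\rho/s}.$$
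Following [ADW, Hi], one compares these spaces by the connection obtained by orthogonal projection. Let $\Pi_s$ be the projection onto $H_s$. Up to a constant factor, the curvature of the connection is the Hermitian form
$$\mathcal K_s(\sigma)=\partial_s^2h_s(\sigma)-h_s(T_s\sigma),\qquad T_s\sigma=\Pi_s(\sigma\,\partial_s\log w_s),$$
defined on $\bigcup_{s'>s}H_{s'}$. This is the usual formula for Chern curvature. For normal homogeneous spaces it is the curvature of the Hilbert field of [LS2], and it makes sense for every $M$. Quantization is called *unique* when the curvature is scalar.

**Previous results.** For compact groups, Hall proved that heat flow followed by analytic continuation is unitary onto $H_s$ [Ha1, Ha2]. Florentino, Matias, Mourão and Nunes identified this transform with parallel transport along $t=is$ [FMMN]. Lempert and Szőke posed the uniqueness problem for general $M$ and proved flatness for groups [LS2]. They showed that $S^3$ is the only projectively flat example among simply connected compact symmetric spaces of rank one [LS3]. The best classification I know of is Szőke's [Sz]:

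> A compact, simply connected, irreducible *symmetric space* with projectively flat quantization is a Lie group with a bi-invariant metric.

We remove all symmetry assumptions. For nearby $x,y\in M$, let $\Theta(x,y)$ be the Jacobian of $\exp_y$ at $\exp_y^{-1}x$. With $\Delta=\operatorname{div}\operatorname{grad}$, put
$$u=\Theta^{-1/2},\qquad W(x,y)=\Delta_xu/u .$$
Then $W(x,x)=\operatorname{Scal}(x)/6$.

**Theorem.** *The following are equivalent.*

* **(a)** *$\mathcal K_s$ is a scalar multiple of $h_s$ for each $s$ in some sequence tending to $0$.*
* **(b)** *$\mathcal K_s=0$ for all $s>0$.*
* **(c)** *There is a self-adjoint operator $L$ on $L^2(M)$, bounded below, such that $e^{-sL/2}$ followed by analytic continuation is unitary from $L^2(M)$ onto $H_s$ for all $s>0$.*
* **(d)** *$W(x,y)$ does not depend on $y$.*
* **(e)** *$M$ is locally isometric to a compact Lie group with a bi-invariant metric.*

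*In this case $L=-\Delta+\operatorname{Scal}/6$.*

Condition (d) says that the semiclassical kernel $(4\pi t)^{-n/2}e^{-d^2/4t}u$ solves the heat equation of $L$ exactly. So, for entire tubes, the theorem also answers the local form of Dowker's question of when the sum over classical paths is exact [Do]. We make no claim about (d) for other manifolds.

Three implications are short.

* (c) gives $T_s=L$, hence (b).
* (b) implies (a).
* (e) implies (d). On a maximal torus $u=\varpi/\delta$, where $\delta$ is the Weyl denominator and $\varpi$ is a multiple of the product of the positive roots. The polynomial $\varpi$ is harmonic, and the radial part of $\Delta$ is $\delta^{-1}\Delta_T\,\delta$ plus a constant.

We prove (a)⇒(d) in §3 and (d)⇒(c) in §4. The main step is (d)⇒(e). In §§5–8, the growth of eigenfunctions along complex geodesics defines valuations on a function field. We use them to show that geodesics are trigonometric polynomials, with frequencies that are algebraic in the initial velocity. In §9, (d) forces geodesics to refocus in algebraic families. Since the exponential function is transcendental, the frequencies are constant on these families. This makes the frequencies parallel, and holonomy theory finishes the proof.

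## 2. Geometry of the tube

We use the following standard facts [GS, LS1, Le]. The manifold $X$ is Stein, and its complex structure and $\rho$ are real-analytic. Near $M$,
$$\rho(z)=-\tfrac14d^2(z,\bar z),$$
where $\bar v=-v$ and $d^2$ is continued holomorphically. We normalize Hermitian norms so that $|dz_j|=1$ in the flat case. Van Vleck's formula for $\det\partial_x\partial_yd^2$ then gives $|\Omega|^2=\Theta(z,\bar z)$.

Let $\xi$ be the geodesic vector field and $\mathsf r$ the radial vector field on $TM$. Thus $\mathsf r^{1,0}=(\mathsf r+i\xi)/2$. For local holomorphic functions define
$$G(df,dg)=\{f,\xi g\},\qquad\text{where }\{x_j,v_j\}=1\text{ in the flat case}.$$
Applying $\xi$ to $\{f,g\}=0$ shows that $G$ is a symmetric tensor.

Write $f_t(v)=f(\gamma_v(t))$. For real $t$, the bracket $\{f_t,\xi g_t\}$ is the Riemannian product of $df$ and $dg$ at $\gamma_v(t)$. Continuing to $t=i$, we see that $G$ is the holomorphic extension of the cometric near $M$. By analyticity, $G$ is holomorphic on $X$, though it may degenerate. The Gauss lemma gives, near $M$ and hence everywhere,
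$$G(\partial\rho,\cdot)=-\mathsf r^{1,0}.\tag{1}$$

Fix $v\in T_yM$. Let
$$A(t),J(t):T_yM\otimes\mathbb C\to T^{1,0}_{\gamma_v(t)}X$$
be the horizontal and vertical derivatives of $v\mapsto\gamma_v(t)$. These are the holomorphic continuations of the Jacobi tensors.

For $\operatorname{Im}t\neq0$ we have $\{f_t,\overline{f_t}\}=-2i\operatorname{Im}t\,|df|^2$. The left side vanishes if $J^Tdf=0$, so $J(t)$ is invertible. The matrix $F=J^{-1}A$ is symmetric because $\{f_t,g_t\}=0$. With $\alpha=J^Tdf$ and $\beta=J^Tdg$, the brackets give
$$|df|^2=-\frac{\operatorname{Im}F(t)\,\alpha\cdot\bar\alpha}{\operatorname{Im}t},\qquad G(df,dg)=-F'(t)\,\alpha\cdot\beta .$$
So $-F$ is a meromorphic Herglotz function, as in [LS1]. Its Herglotz representation gives
$$-F'(t)=B+\sum_j\frac{B_j}{(t-t_j)^2},\qquad-\frac{\operatorname{Im}F(t)}{\operatorname{Im}t}=B+\sum_j\frac{B_j}{|t-t_j|^2}.\tag{2}$$
Here $B,B_j\ge0$, $t_0=0$ and $B_0=I$. The other $t_j$ are conjugate times, and the range of $B_j$ lies in $\ker J(t_j)$. It follows that
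$$|G(df,dg)|\le|df|\,|dg|,\qquad\|J(t)\|\le|t|.\tag{3}$$
It also follows that $|\det J(t)|^{-1}$ grows at most polynomially on vertical rays.

Let $R$ be the Jacobi operator along $\gamma_v$. Inverting the standard expansion of the metric in normal coordinates gives
$$-t^2F'(t)=t^2(J^TJ)^{-1}=I+\tfrac13Rt^2+\tfrac16R't^3+\left(\tfrac1{20}R''+\tfrac1{15}R^2\right)t^4+O(t^5).\tag{4}$$
In particular, (2) and (4) show that $M$ has nonnegative sectional curvature.

Define an operator on functions on $X$ by $Pf=-\operatorname{div}G(\partial f,\cdot)$. It equals its formal transpose. By (1),
$$P\,b(\tau)=\tfrac14\Big(b''+\frac{n-1}\tau b'\Big),\qquad\text{so}\qquad Pw_s=\bar Pw_s=\partial_sw_s.\tag{5}$$

The operator $P$ commutes with multiplication by antiholomorphic functions. Hence there is an operator $\widetilde L$ on sections of $\kappa$ with
$$\langle\widetilde L\sigma,\sigma'\rangle=P\langle\sigma,\sigma'\rangle\qquad\text{for all local holomorphic }\sigma'.\tag{6}$$
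Near $M$ we have $|\Omega^{1/2}|^2=1/u(z,\bar z)$, and Liouville measure is a constant times $u^2\,\Omega\wedge\bar\Omega$. The identity
$$\operatorname{div}\big(u^2\nabla(f/u)\big)=u\Delta f-f\Delta u\tag{7}$$
therefore gives
$$\widetilde L=-\Delta+W(z,\bar z)\tag{8}$$
near $M$, where $\Delta$ is the holomorphic extension of the Laplacian.

## 3. The leading term of the curvature

**Proposition 1.** *There are $\tau_0,c>0$ with the following property. For $\tau(z_0)\le\tau_0$ and small $s$, there are nonzero sections $\sigma_s\in\bigcup_{s'>s}H_{s'}$ with*
$$|\sigma_s(z_0)|^2w_s(z_0)\ge cs^{-n}h_s(\sigma_s)\tag{9}$$
*and*
$$\lim_{s\to0}\frac{s\,\mathcal K_s(\sigma_s)}{h_s(\sigma_s)}=2(\mathsf r^{0,1}W)(z_0).\tag{10}$$

*Proof.* The determinant $\det G$ is a holomorphic section of $\kappa^{-4}$, equal to $\Omega^{-2}$ near $M$. Its norm is at most $1$ by (3). The singular metric $|\cdot|^2|\det G|^{-1/2}e^{-\rho/s}$ on $\kappa^{-1}$ has curvature at least $i\partial\bar\partial\rho/s$.

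Write $\kappa=K_X\otimes\kappa^{-1}$. For a $\bar\partial$-closed form $\beta$ supported near $M$, the Hörmander–Demailly theorem [De] then solves $\bar\partial e=\beta$ with
$$\int|e|^2e^{-\rho/s}\le Cs\int|\beta|^2e^{-\rho/s}.$$
The determinant of the extended metric is used in a similar way in [So].

Let $\chi$ be a cutoff equal to $1$ near $z_0$, and put
$$k=\exp\Big(\frac{2\rho(z,\bar z_0)-\rho(z_0)}{2s}\Big)\Omega^{1/2},\qquad\rho(z,\bar z_0)=-\tfrac14d^2(z,\bar z_0).$$
Then $|k|^2e^{-\rho/s}=|\Omega|e^{-D(z)/s}$, where $D(z)\asymp|z-z_0|^2$.

Solve $\bar\partial e=k\,\bar\partial\chi$ with the parameter $s'$ given by $1/s'=1/s-1$, and set $\sigma_s=\chi k-e$. Each $\rho^je$ has norm $O(e^{-c/s})$. The mean value inequality on a ball of radius $s$ shows that $e$ is also negligible at $z_0$. This proves (9).

Write $\approx$ for equality up to $O(e^{-c/s})$. All terms containing derivatives of $\chi$ have this size. Integration by parts, using (5) and (6), gives $T_s\sigma_s\approx\Pi_s(\chi\widetilde Lk)$. The $\bar\partial$ estimate shows that $\chi\Delta k$ is exponentially close to $H_s$. Since $W$ is bounded on the support of $\chi$, (8) gives
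$$h_s(T_s\sigma_s)=h_s(\chi\widetilde Lk)+O(h_s(\sigma_s)).$$

Next, $\partial_s^2w_s=P\bar Pw_s$. Therefore
$$\partial_s^2h_s(\sigma_s)\approx\int\chi\langle\widetilde Lk,k\rangle\bar Pw_s\approx\int\chi\langle-\Delta k,\widetilde Lk\rangle w_s+\int\chi|k|^2\,W\bar Pw_s,$$
where the section is held fixed in the differentiation. Similarly,
$$h_s(\chi\widetilde Lk)\approx\int\chi\langle-\Delta k,\widetilde Lk\rangle w_s+\int\chi|k|^2\,\bar P(Ww_s).$$
By (1),
$$W\bar Pw_s-\bar P(Ww_s)=\Big(\frac2s\,\mathsf r^{0,1}W-\bar PW\Big)w_s.$$
The measure $|k|^2w_s$ concentrates at $z_0$, so (10) follows. ∎

**Proof of (a)⇒(d).** Under (a), the limit in (10) does not depend on $z_0$. It vanishes for $z_0\in M$, so $\mathsf r^{0,1}W=0$. Thus $W(\gamma(t),\gamma(\bar t))$ is holomorphic in $t$ for every geodesic $\gamma$. Hence $W(\gamma(a),\gamma(b))$ does not depend on $b$, which is (d). ∎

## 4. The unitary transform

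*From now on we assume (d).* Put $L=-\Delta+\operatorname{Scal}/6\ge0$, and let $\phi_0>0$ be its ground state.

By (8), $\widetilde L$ has holomorphic coefficients near $M$, and by analyticity it has them everywhere. The level sets of $\tau$ are noncharacteristic for $\tau>0$, since $G(\partial\rho,\partial\rho)=-\rho$. By Zerner's theorem [Ze], a holomorphic solution of a holomorphic linear equation extends across a noncharacteristic real hypersurface. So each eigenfunction $\phi$ of $L$ extends to a holomorphic section $\sigma_\phi$ on all of $X$.

Let $j(r)$ be the mean of $e^{r\theta_1}$ over $\theta\in S^{n-1}$. For $r\ge0$ we have $j(r)\asymp e^r(1+r)^{-(n-1)/2}$. Normalize Liouville measure $dz$ on the unit sphere bundle $SM$ so that each fibre has mass one. Put
$$\|\sigma\|_\tau^2=\int_{SM}|\sigma(\tau z)|^2dz.$$

Let $L\phi=\lambda\phi$, and let $\sigma$ be any holomorphic section. By (5) and (6), the function $b(\tau)=\int_{SM}\langle\sigma_\phi,\sigma\rangle(\tau z)\,dz$ solves $b''+\frac{n-1}\tau b'=4\lambda b$. Therefore $b(\tau)=b(0)\,j(2\tau\sqrt\lambda)$.

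Expand $\sigma|_M=\sum c_k\phi_k$ in orthonormal eigenfunctions. By Bessel's inequality, $\sum c_k\sigma_{\phi_k}$ converges in $L^2_{\rm loc}(X)$. Its sum agrees with $\sigma$ on $M$, hence everywhere. Consequently
$$\|\sigma\|_\tau^2=\sum|c_k|^2j(2\tau\sqrt{\lambda_k}),\qquad h_s(\sigma)=\sum|c_k|^2e^{s\lambda_k}.\tag{11}$$
This proves **(d)⇒(c)**. It remains to prove (d)⇒(e).

## 5. Growth rates

Let $\mathcal E$ be the space of finite sums of eigenfunctions. For $\phi\in\mathcal E$, let $\deg\phi$ be the square root of the largest eigenvalue occurring in $\phi$. Put $\mathcal E_l=\{\deg\le l\}$. Weyl's law gives $\dim\mathcal E_l\sim v_0l^n/n!$ with $v_0>0$.

Let $\mathcal R$ be the ring of holomorphic functions on $X$ with $|f|\le Ce^{C\tau}$ for some $C$. By (11), $\mathcal R\mathcal E\subset\mathcal E$.

For $\phi\in\mathcal E$, $z\in SM$ and $\operatorname{Im}t\ge0$, define
$$\Phi(z,t)=\sigma_\phi(\gamma_z(t))\cdot\det(J(t)/t)^{1/2},\qquad\Phi(z,0)=\phi(\gamma_z(0)).$$
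This is a scalar function, linear in $\phi$, and $\Phi^2$ is entire in $t$. For real $t$ we have $\Phi^2=\Theta(tz)\,\phi(\exp tz)^2$, where $\Theta(v)=\det d\exp_v$.

Suppose $L\phi=\lambda\phi$. In normal coordinates at $y$, (7) gives $\partial_i\big(g^{ij}\partial_j(\phi/u)\big)=-\lambda\phi/u$. By the Gauss lemma, the spherical means of $\phi/u$ solve Bessel's equation. Analytic continuation in $t$ then gives
$$\int_{S_yM}\Phi(z,t)\,dz=\phi(y)\,j(it\sqrt\lambda),\qquad\operatorname{Im}t\ge0.\tag{12}$$

We use the following observation. Let $\Psi(z,t)$ be continuous, entire in $t$, and bounded for real $t$. Suppose that $\int|\Psi|^\alpha dz\le Ce^{\alpha\mu|t|}$ for some $\alpha>0$. Fubini's theorem and subharmonicity show that $\Psi(z,\cdot)$ has exponential type at most $\mu$ for almost every $z$. Phragmén–Lindelöf and continuity then give $|\Psi|\le Ce^{\mu|\operatorname{Im}t|}$ everywhere.

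With (3) and (11), the observation has two consequences.

* The function $\Phi^2$ has exponential type at most $2\deg\phi$.
* A product of four elements of $\mathcal E$ lies in $\mathcal R$. Indeed it extends to $X$ as $\sigma_1\sigma_2\sigma_3\sigma_4\det G$, and we take $\alpha=1/2$.

In particular, finitely many real functions $\phi_0^3\phi_k\in\mathcal R$ embed $M$ in Euclidean space.

**Lemma 2.** *To nonzero $f\in\mathcal R$ and $\phi\in\mathcal E$ one can attach continuous functions $p_f,p_\phi$ on $SM$ with the following properties.*

1. *$p_{fg}=p_f+p_g$ and $p_{f\phi}=p_f+p_\phi$. The function attached to a sum is at most the maximum of those attached to its terms.*
2. *$|f(\tau z)|\le e^{\tau p_f(z)}\sup_M|f|$. As $r\to\infty$, $r^{-1}\log|f(r\tau z)|\to\tau p_f(z)$ in measure on $\{1/2\le\tau\le1\}$.*
3. *$|p_\phi|\le\deg\phi=\max p_\phi$, and $p_\phi$ has Lipschitz constant at most $C\deg\phi$.*

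*Proof.* We recall the one-variable theory, including the Ahlfors–Heins theorem [Bo]. Let $\Psi\not\equiv0$ be entire of exponential type at most $\mu$ and bounded on $\mathbb R$. Write it as a superposition of the $e^{-i\eta t}$, and let $\iota\in[-\mu,\mu]$ be the top of its spectrum. Then $|\Psi(a+i\tau)|\le e^{\iota\tau}\sup_{\mathbb R}|\Psi|$. For each real $a$, the quotient $\tau^{-1}\log|\Psi(a+i\tau)|$ tends to $\iota$ outside a set of finite logarithmic length.

Now let $\Psi$ be $f\circ\exp$ or $\Theta\cdot(\phi\circ\exp)^2$. This is a bounded function on $TM$, of exponential type at most some $\mu$ on every line through the origin of a fibre. Let $\iota(v)$ be the top of the spectrum of $t\mapsto\Psi(tv)$. It is the growth rate of $|f|$, or of $|\sigma_\phi|^2$, along any vertical ray in the complex geodesic, because $\det J$ contributes only polynomial factors. So $\iota$ is invariant under the geodesic flow.

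On a fixed fibre, Bernstein's inequality bounds the homogeneous Taylor polynomials of $\Psi$. Thus $\Psi$ is entire of exponential type on the fibre, and its Fourier transform $\widehat\Psi$ has compact support. Let $H$ be the support function of $\operatorname{supp}\widehat\Psi$. Clearly $\iota\le H$. We claim that $\iota=H$ almost everywhere.

Suppose $\iota\le a$ on a set $S$ of positive measure. For smooth $\chi$ supported in $(a,\infty)$, the smooth function $v\mapsto\langle\widehat\Psi,\chi(\eta\cdot v)\rangle$ vanishes on $S$. So it vanishes to infinite order at each density point $v$ of $S$. Every such $\chi$ is the derivative of another one, so all moments of $\chi(\eta\cdot v)\widehat\Psi$ vanish. Hence $H(v)\le a$. Letting $a$ range over $\mathbb Q$ proves the claim.

The vertical distributional derivatives of $\iota$ are therefore bounded by $\mu$. The vertical spaces and their images under the flow for a short fixed time span the tangent spaces of $\{|v|<2\}$. So $\iota$ agrees almost everywhere with a $C\mu$-Lipschitz function. This function defines $p_f$, or $2p_\phi$.

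Properties 1 and 2 and the bound $|p_\phi|\le\deg\phi$ follow from the one-variable theory and continuity. So does the bound $|\Phi(z,i\tau)|\le Ce^{\tau p_\phi(z)}$. Finally, apply (12) to each eigencomponent of $\phi$, with $t=i\tau$, at a point $y$ where the top component is nonzero. This gives $\max p_\phi\ge\deg\phi$. ∎

For a continuous function $\theta$ on $SM$, let $\mathcal R(\theta)=\{f:p_f\le\theta\}$. We have $\mathcal R(l)\phi_0\subset\mathcal E_{l+C}$ and $\phi_0^3\mathcal E_l\subset\mathcal R(l+C)$. Hence
$$\dim\mathcal R(l)\sim v_0l^n/n!.\tag{13}$$

Let $K$ be the fraction field of $\mathcal R$. It is also the set of quotients of elements of $\mathcal E$. Choose $f_1,\dots,f_n\in\mathcal R$ that are coordinates near some point. If $d$ elements of $\mathcal R$ are linearly independent over $\mathbb C(f_1,\dots,f_n)$, then $\dim\mathcal R(l)\ge(cd+o(1))l^n$ with $c>0$ independent of $d$. So by (13), $K$ is a finite extension of $\mathbb C(f_1,\dots,f_n)$.

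Each $z\in SM$ defines a valuation of $K$ by
$$\nu_z(f/g)=p_f(z)-p_g(z).$$
We write valuations as degrees, so $\nu(q+q')\le\max(\nu(q),\nu(q'))$ and $\nu(0)=-\infty$. We write $q\equiv q'$ *at* $z$ if $\nu_z(q-q')<0$. This is an open condition on $z$.

We record three facts.

**(F1)** *Given $q,q'\in K^*$, the equality $\nu_z(q+cq')=\max(\nu_z(q),\nu_z(q'))$ holds for all $z$, except for countably many $c\in\mathbb C$.*

Indeed, the sets where $q/q'\equiv-c$ are open and pairwise disjoint.

**(F2)** *Some $e\in\mathcal R$ has $p_e>0$ everywhere.*

Along each geodesic, one of the real embedding functions is nonconstant, so its growth rate is positive. Now use (F1).

**(F3)** *There is a constant $C$ with $\nu_z(\partial q/\partial f_i)\le\nu_z(q)+C$ for all $q\in K$ and all $z$.*

It suffices to treat $q\in\mathcal R$. After composing with $\exp_y$, the function $\partial q/\partial f_i$ is a quotient of two Jacobian determinants. Differentiation does not enlarge Fourier supports, so the numerator has growth rate at most $p_q+C$ almost everywhere. The denominator is a fixed nonzero bounded function of exponential type, so its growth rate is at least $-C$ almost everywhere. Continuity gives the inequality for all $z$.

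For $f,g\in K^*$ put $[f,g]=G(df/f,dg/g)$. For $\psi\in K^*\phi_0$,
$$-2[f,g]=\frac{L(fg\psi)}{fg\psi}-\frac{L(f\psi)}{f\psi}-\frac{L(g\psi)}{g\psi}+\frac{L\psi}\psi.\tag{14}$$
Taking $f,g\in\mathcal R$ and $\psi=\phi_0$ shows that the bracket takes values in $K$.

## 6. Growth rates determine eigenvalues

Call a subset of $SM$ *basic* if it has the form $\{z:\nu_z(q)>0\}$ with $q\in K^*$. By (F1), finite intersections of basic sets are basic.

**Lemma 3.** *Every nonempty basic set $O$ contains all the maximum points of $p_f$ for some $f\in\mathcal R$.*

The proof adapts the variational argument used for equidistribution in [Yu].

*Proof.* Write $O=\{p_g>p_h\}$ with $g,h\in\mathcal R$. By (F2) we may assume $p_h>0$. Put $\chi=\max(p_g,p_h)-p_h$ and
$$\operatorname{vol}(\theta)=\limsup_{l\to\infty} n!\,l^{-n}\dim\mathcal R(l\theta).$$

*Step 1. For rational $0<\varepsilon<1$,*
$$\operatorname{vol}(1+\varepsilon\chi)+\operatorname{vol}(1-\varepsilon\chi)\ge2v_0-C\varepsilon^2.\tag{15}$$

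Let $V\subset\mathcal R$ be a finite-dimensional subspace containing $1$. On a suitable smooth projective model of $K$, the space $V$ generates a line bundle $\mathcal O(D_V)$ with $D_V$ effective. Put $p_V=\max_{f\in V}p_f$.

If $f\in H^0(\sum m_iD_{V_i})$ with $m_i\in\mathbb Z$, then $f$ is integral over $\mathcal R$. So $f$ is holomorphic of exponential growth, that is, $f\in\mathcal R$. Using local generators at the centre of $\nu_z$, we also get $p_f\le\sum m_ip_{V_i}$.

Put $N_k=D_{\mathcal R(k)}/k$. We claim that $\liminf(N_k^n)\ge v_0$. Consider the lexicographic order of vanishing at a point where elements of $\mathcal R$ give coordinates. Its values on the spaces $\mathcal R(k)$ form a graded semigroup that generates $\mathbb Z^{n+1}$. The associated Newton–Okounkov convex set has nonempty interior. By (13), applied to finitely generated subsemigroups, it has finite volume. So it is bounded. Fujita approximation for semigroups [LM, Proposition 3.1] now gives, for each $\delta>0$ and all large $k$,
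$$\liminf_{l\to\infty}\ n!\,(kl)^{-n}\dim\mathcal R(k)^l\ge v_0-\delta.$$
This proves the claim.

Let $D_1,D_2$ be the divisors of the spans of $\{1,g,h\}$ and $\{1,h\}$. The mixed intersection numbers of the nef divisors $N_k,D_1,D_2$ are bounded by $(N_k+D_1+D_2)^n$. By (13), this is bounded independently of $k$.

Siu's inequality says that $\operatorname{vol}(N-N')\ge N^n-nN^{n-1}N'$ for nef $N,N'$ [La, Theorem 2.2.15]. It gives
$$\operatorname{vol}(1\pm\varepsilon\chi)\ge N_k^n\pm n\varepsilon N_k^{n-1}(D_1-D_2)-C\varepsilon^2 .$$
Adding the two inequalities and letting $k\to\infty$ proves (15).

*Step 2.* Suppose the lemma is false. Then every $p_f$ attains its maximum at a point where $\chi=0$, so $\mathcal R(l+l\varepsilon\chi)=\mathcal R(l)$. By (15), the space
$$S_l=\mathcal R(l-l\varepsilon\chi)\,\phi_0$$
has codimension at most $C\varepsilon^2l^n$ in $\mathcal E_{l+C}$ for infinitely many $l$.

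Choose $\delta>0$ and a nonempty open set $U$ on which $\chi>4\delta$. Put $\eta=\varepsilon\delta$ and $s=\tau_0/l$, and let
$$\mathcal U=\{\tau z:z\in U,\ 1-2\eta\le\tau/\tau_0\le1-\eta\}.$$
By (9), every orthonormal basis $(e_k)$ of $H_s$ satisfies
$$\sum_k\int_{\mathcal U}|e_k|^2w_s\ge c\,\varepsilon\, l^n,\tag{16}$$
with $c>0$ independent of $\varepsilon$.

Let $V_l$ be the span of the eigenfunctions with $(1-3\eta)l\le\sqrt\lambda\le l$. We choose the basis in three parts.

* *Eigenfunctions outside $V_l$.* By (11), the distribution of $\tau$ under $|e_k|^2w_s$ is that of the length of a Gaussian vector in $\mathbb R^n$. This vector has covariance $\frac s2I$ and a mean of length $s\sqrt{\lambda_k}$. That length is at distance at least $\tau_0\eta$ from $\tau(\mathcal U)$. By Weyl's law, these terms contribute $o(1)$ in total.
* *A basis of $S_l\cap V_l$.* Let $\phi$ in this space have $L^2(M)$ norm one. Lemma 2 and the Sobolev inequality give $|\sigma_\phi|\le Cl^ne^{\tau l(1-4\eta)}$ on $\mathcal U$. By (11), $\|\sigma_\phi\|_\tau\ge cl^{-n}e^{\tau l(1-3\eta)}$. So these terms also contribute $o(1)$.
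* *A basis of the orthogonal complement of $S_l\cap V_l$ in $V_l$.* These terms contribute at most $C\varepsilon^2l^n$.

For small $\varepsilon$ this contradicts (16). ∎

**Lemma 4.** *For $q\in K^*$, $r\ge1$ and $T>0$,*
$$\int_{\{\tau\le r,\ |\log|q||\le T\}}|dq/q|^2\le C_q\,T(r+T)\,r^{n-2}.$$

*Proof.* Write $q=g/h$ with $g,h\in\mathcal R$. Let $\beta$ be the convex function with $\beta''=1_{[-T,T]}/2T$ that vanishes on $(-\infty,-T]$. Then $U=\log|h|+\beta(\log|q|)$ is plurisubharmonic. Its Kähler Laplacian is at least $c\,\beta''(\log|q|)\,|dq/q|^2$.

We have $\log|h|\le U\le C\tau+C+T$. The mean of $\log|h(\tau z)|$ over $SM$ is even in $\tau$. It is convex, by subharmonicity along complex geodesics and flow invariance of $dz$. So it is bounded below, and therefore $\int_{\tau\le2r}|U|\le C(r+T)r^n$.

Now test the Laplacian of $U$ against a cutoff $\chi(\rho/r^2)$. The Laplacian of this cutoff is $O(r^{-2})$, because $\rho$ has constant Laplacian and $|\partial\rho|^2=\rho$. ∎

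**Proposition 5.** *Let $\phi,\phi'$ be eigenfunctions with eigenvalues $\lambda,\lambda'$. If $p_\phi=p_{\phi'}$ on a nonempty basic set $O$, then $\lambda=\lambda'$.*

*Proof.* Take $f$ from Lemma 3. For large $k$, the functions $p_{f^k\phi}$ and $p_{f^k\phi'}$ attain their maxima only in $O$. So they have a common maximum point $z\in O$. By Lemma 2, their common value there is $d=\deg f^k\phi=\deg f^k\phi'$.

The operator $L-d^2$ lowers both degrees. Hence, at $z$,
$$\frac{L(f^k\phi)}{f^k\phi}\equiv d^2\equiv\frac{L(f^k\phi')}{f^k\phi'}.$$
Put $q=\phi/\phi'$ and subtract. We get $2k[f,q]\equiv\lambda-\lambda'$ at $z$, and hence on a nonempty open set $O'\subset O$.

Suppose $\lambda\ne\lambda'$, and fix $\varepsilon\in(0,1)$. Consider the shell $\{\tau z:z\in O',\ r/2\le\tau\le r\}$. By Lemma 2, outside a subset of measure $o(r^n)$ we have
$$|[f,q]|\ge|\lambda-\lambda'|/4k,\qquad|\log|q||\le\varepsilon r,\qquad|\log|f||\le Cr.$$
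Integrate the first inequality. Then (3), Cauchy–Schwarz and Lemma 4 give $|\lambda-\lambda'|\le C\sqrt\varepsilon$, with $C$ independent of $\varepsilon$. This is a contradiction. ∎

## 7. A monomial valuation

**Proposition 6.** *There are a point $z\in SM$ and a real symmetric biadditive form $c$ on $\Gamma=\nu_z(K^*)$ such that, with $\nu=\nu_z$,*
$$[f,g]\equiv-c(\nu(f),\nu(g))\quad\text{at }z,\qquad f,g\in K^*.\tag{17}$$
*Moreover, there is $\varepsilon_0>0$ with $c(a,a)\ge\varepsilon_0^2a^2$ for all $a\in\Gamma$.*

*Proof.* Take $e$ from (F2). Let $Z$ be the image of $SM$ under the map
$$z\mapsto\big(\nu_z(q)/p_e(z)\big)_{q\in K^*}.$$
It is a compact Hausdorff space, and the basic sets form a base of its topology.

Each point $z$ defines a flag in $\mathcal E_l$, made of the subspaces $\{\phi:p_\phi(z)\le a\}$. The functions $(p_\phi-p_{\phi_0})/p_e$ with $0\ne\phi\in\mathcal E_l$ descend to $Z$. By Lemma 2 they form a precompact, hence equicontinuous, family. So the flag at any point of $Z$ near $z$ refines the flag at $z$.

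Since the length of the flag is bounded, it is locally constant on a dense open subset of $Z$. Call $z$ *good* if the flag is locally constant at $z$ for every integer $l$. By Baire's theorem, good points are dense in $Z$.

Let $z$ be good. By Proposition 5, eigenfunctions with different eigenvalues have different values $p_\phi(z)$. So every nonzero $\psi\in\mathcal E$ has a unique dominant eigencomponent at $z$. Its eigenvalue $\lambda$ depends only on $p_\psi(z)$, and $L\psi/\psi\equiv\lambda$. Now (14) gives (17) for $f,g\in\mathcal R$. Biadditivity of the bracket extends (17) to $K^*$.

For the inequality, let $q=g/h$ with $g,h\in\mathcal R$ and $a=\nu(q)>0$. Put $\varepsilon_0=\min p_e/(2\max p_e)$. Choose a basic neighbourhood $O$ of $z$ on which $[q,q]\equiv-c(a,a)$ and $\nu_{z'}(q)\ge\varepsilon_0a$.

By Lemma 3, there is $\psi_0=f^kgh\phi_0$ for which $p_{\psi_0}$ has a maximum point $z'\in O$. Put $\psi_{\pm1}=q^{\pm1}\psi_0\in\mathcal E$, and choose $l$ so that $\mathcal E_l$ contains all three $\psi_j$. Choose a good point $z''\in O$ whose flag in $\mathcal E_l$ refines the flag at $z'$. Let $\lambda_j$ be the eigenvalue of the dominant component of $\psi_j$ at $z''$.

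This component has the same growth rate as $\psi_j$ at $z''$, and so also at $z'$. Lemma 2 gives
$$\lambda_{\pm1}\ge p_{\psi_{\pm1}}(z')^2,\qquad\lambda_0\le(\deg\psi_0)^2=p_{\psi_0}(z')^2.$$
Using (14) at $z''$, we get
$$2c(a,a)=\lambda_1+\lambda_{-1}-2\lambda_0\ge2\nu_{z'}(q)^2\ge2\varepsilon_0^2a^2.\qquad∎$$

Fix this $\nu$. Its value group $\Gamma\subset\mathbb R$ has finite rational rank $r$, with $1\le r\le n$. The inclusion $\Gamma\subset\mathbb R$ extends to a linear form on $\Gamma\otimes\mathbb R$. By Proposition 6, this form vanishes on the kernel of $c$.

So if the values of $x_1,\dots,x_r\in K$ form a rational basis of $\Gamma$, there are real numbers $b_i$ with
$$\sum_ib_i\,c(\nu(x_i),a)=a\qquad(a\in\Gamma).\tag{18}$$
The derivation $Dg=-g\sum_ib_i[x_i,g]$ of $K$ then satisfies
$$Dg/g\equiv\nu(g)\qquad(g\ne0).\tag{19}$$

**Proposition 7.** *The residue field of $\nu$ has transcendence degree $n-r$ over $\mathbb C$.*

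The proof follows Ostrowski's method for series solutions of algebraic differential equations; compare [GrS].

*Proof.* By (19), $D$ preserves the maximal ideal $\{\nu<0\}$. By the main theorem of [ADH], $K$ has a spherically complete valued differential field extension $\widetilde K$ with the same value group and residue field, in which $D$ still preserves the maximal ideal $\mathfrak m$. Every nonzero element of $\widetilde K$ lies in $K^*(1+\mathfrak m)$, so (19) holds in $\widetilde K$.

On $\mathfrak m$, the map $D$ is an isometry that is bijective on leading terms. By spherical completeness, it maps $\mathfrak m$ onto $\mathfrak m$.

Call $e\ne0$ *homogeneous* if $De=\nu(e)e$. Given $g\ne0$, solve $Dx=Dg/g-\nu(g)$ with $x\in\mathfrak m$. Then $g\exp(-x)$ is homogeneous and has the same leading term as $g$. By (19) it is the only such element. So the ring $E$ of finite sums of homogeneous elements is isomorphic to the graded ring of $\nu$. Its transcendence degree is $r$ plus that of the residue field, and is at most $n$. We must show that it equals $n$.

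Let $y\in K$. Subtracting leading terms repeatedly, we get homogeneous elements $e_1,e_2,\dots$ with values $a_1>a_2>\cdots$. With $y_i=e_1+\dots+e_i$, we have $\nu(y-y_i)=a_{i+1}$.

*Claim: either the process stops, or $a_i\to-\infty$.*

Suppose instead that $a_i\downarrow a\in\mathbb R$. Write $\mathbf y=(y,Dy,\dots,D^ny)$, and define $\mathbf y_i$ in the same way. There is a nonzero complex polynomial $Q$ with $Q(\mathbf y)=0$. Let $Q_\alpha$ be its Taylor coefficients at $\mathbf y$.

Among the indices $\alpha$ that maximize $\nu(Q_\alpha)+|\alpha|a$, choose one of greatest length. It is nonzero. Replace $Q$ by $\partial^\beta Q$, where $\beta\le\alpha$ and $|\beta|=|\alpha|-1$. The new polynomial need not vanish at $\mathbf y$. With $b=\max_j\nu(\partial_jQ(\mathbf y))$, it satisfies
$$\nu(Q(\mathbf y))\le b+a,\qquad\nu(Q_\alpha)+|\alpha|a<b+a\quad(|\alpha|\ge2).$$

Let $q_j$ be the homogeneous leading term of $\partial_jQ(\mathbf y)$ if this element has value $b$, and let $q_j=0$ otherwise. Put $\pi(x)=\sum_{j=0}^nq_jx^j\neq0$. For a fixed large $i$, Taylor's formula gives
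$$\nu\big(Q(\mathbf y_i)+\pi(D)(y-y_i)\big)\le b+a.$$
For large $m$ we have $\pi(a_{m+1})\ne0$. Hence the element
$$Q(\mathbf y_i)+\sum_{i<l\le m}\pi(a_l)e_l\ \in E$$
has value exactly $b+a_{m+1}$. No term of the sum over $l$ has this value. So $Q(\mathbf y_i)$ has a homogeneous term of value $b+a_{m+1}$ for every large $m$. But $Q(\mathbf y_i)\in E$ has only finitely many terms. This proves the claim.

Thus $y$ lies in the closure of $E$. Also
$$e_1=\lim_m\prod_{l=2}^m\frac{D-a_l}{a_1-a_l}\,y$$
lies in the closure $\widehat K$ of $K$. Every homogeneous element is the leading term of some $y\in K$. So $E$ is a dense subring of $\widehat K$.

By (F3), the $n$ derivations $\partial/\partial f_i$ extend continuously to $\widehat K$. Suppose $E$ had transcendence degree less than $n$. Then a nontrivial $\widehat K$-linear combination of these derivations would kill a transcendence basis of $E$. It would therefore kill $E$, and by density all the $f_i$. This is impossible. ∎

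## 8. Geodesics are trigonometric polynomials

**Proposition 8.** *For each $f\in\mathcal R$ there is an $N$ such that, for every $v\in TM$, the function $f(\gamma_v(t))$ is a linear combination of at most $N$ exponentials $e^{i\mu t}$ with $\mu\in\mathbb R$.*

*Proof.* Assume $f\neq0$.

*Step 1: coordinates at infinity.* Choose $q_1,\dots,q_r\in K$ whose values form a rational basis of $\Gamma$. By Proposition 7, there are $q_{r+1},\dots,q_n$ of value zero with algebraically independent residues.

By resolution of singularities, there is a smooth projective model $Y$ of $K$ with two properties. The functions $q_i$ and $[q_i,q_j]$ are morphisms to $\mathbb P^1$. The divisors of $f$ and of the $q_i$ lie in one divisor with simple normal crossings.

Let $Y_0\subset Y$ be the centre of $\nu$. The independent residues give $\dim Y_0\ge n-r$. The independent values show that at least $r$ components of the divisor contain $Y_0$. So $Y_0$ is a stratum of codimension exactly $r$.

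Near a general point of $Y_0$, let $x_1,\dots,x_r\in K$ be equations of these components, and put $x_i=q_i$ for $i>r$. These are local coordinates. The function $f$ and the $q_i$ are Laurent monomials in $x_1,\dots,x_r$ times units. The matrix expressing the $d\log q_i$ in terms of the $d\log x_j$ is block triangular and invertible on $Y_0$.

The functions $[q_i,q_j]$ have value at most $0$, so they are regular at our point. Hence the functions $g^{ij}=[x_i,x_j]$ are regular there too. By (17), they are constant on $Y_0$:
$$g^{ij}|_{Y_0}=-c(\nu(x_i),\nu(x_j)).$$
These constants vanish if $i>r$ or $j>r$.

*Step 2: an open set of convergent trajectories.* The tensor $G$ is rational on $Y$, so its geodesic flow is given by a rational vector field on $T^*Y$. Writing covectors as $\sum k_i\,d\log x_i$, the equations are
$$\dot x_i=x_i\sum_jg^{ij}k_j,\qquad\dot k_l=-\tfrac12\sum_{i,j}x_l\frac{\partial g^{ij}}{\partial x_l}k_ik_j .$$
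They are holomorphic in $(x,k)$, and every point with $x\in Y_0$ is an equilibrium.

Take $k=(-b_1,\dots,-b_r,0,\dots,0)$, with the $b_i$ from (18). At this equilibrium $\sum_jg^{ij}k_j=\nu(x_i)<0$ for $i\le r$. The other components of the vector field are $O(|x_1|+\dots+|x_r|)$. So every trajectory that starts nearby converges exponentially to an equilibrium as $t\to+\infty$.

For every $m$, such a trajectory equals an exponential polynomial up to $O(e^{-mt})$. To see this, let $y=O(e^{-\delta t})$ be its deviation from the limit. It solves an analytic equation $\dot y=\Lambda y+O(|y|^2)$ with a constant matrix $\Lambda$. If $y$ has an expansion up to $O(e^{-mt})$, then the nonlinear term has one up to $O(e^{-(m+\delta)t})$. Variation of constants then gives an expansion of $y$ up to $O(e^{-(m+\delta/2)t})$.

The quotient $\dot f/f$ is holomorphic in $(x,k)$. So $f$ has expansions of the same kind along those trajectories on which all $x_i\neq0$. Therefore its Laplace transform along each of them extends meromorphically to $\mathbb C$.

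*Step 3: the expansion is finite.* Let $f^{(j)}$ be the $j$-th derivative of $f$ along the flow. Choose an affine Zariski open set $U\subset T^*Y$ on which $f$ and the vector field are regular. Then $f^{(j)}$ is a polynomial of degree $O(j+1)$ on $U$.

A small ball in the real phase space $T^*M$ maps onto a maximally totally real, hence nonpluripolar, compact subset of $U$. On this set, Bernstein's inequality gives $|f^{(j)}|\le C^{j+1}$. By Sadullaev's theorem [Sa], the extremal function of a nonpluripolar compact subset of an irreducible affine variety is locally bounded. Hence $|f^{(j)}(w)|\le C(w)^{j+1}$ for every $w\in U$.

So along each trajectory from Step 2 that starts at a point $w\in U$, the function $f$ is entire of exponential type. Its Laplace transform $\sum_jf^{(j)}(w)\zeta^{-j-1}$ is holomorphic at infinity. It is also meromorphic on $\mathbb C$, so it is rational.

By Kronecker's theorem, rationality is equivalent to the vanishing of all large Hankel determinants $H_m=\det(f^{(i+j)})_{0\le i,j<m}$ at $w$. The algebraic sets $\{H_m=0\text{ for all }m>N\}$ thus cover a nonempty open subset of $U$. By Baire's theorem, one of them is all of $U$.

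For this $N$, the same determinants vanish on $TM$. So every $f(\gamma_v(t))$ solves a linear differential equation with constant coefficients, of order at most $N$. It is bounded on $\mathbb R$, so it has the stated form. ∎

## 9. Conjugate points and the end of the proof

Fix $0\neq f\in\mathcal R$, and take the least possible $N$ in Proposition 8. The set $\mathcal D=\{H_N\ne0\}\subset TM$ is open and dense. It is invariant under the flow and under nonzero scalings. On $\mathcal D$,
$$f(\gamma_v(t))=\sum_{k=1}^Nc_k(v)e^{i\mu_k(v)t},\qquad\mu_1<\dots<\mu_N,\quad c_k\ne0.$$

The frequencies $\mu_k$ are the simple roots of a polynomial whose coefficients are rational in the $f^{(j)}$. So the $\mu_k$ and $c_k$ are real-analytic on $\mathcal D$ and semialgebraic on each fibre. The $\mu_k$ are first integrals, and
$$c_k(\dot\gamma_v(1))=e^{i\mu_k(v)}c_k(v).\tag{20}$$

**Lemma 9.** *For a dense set of $v\in\mathcal D$, the vertical differential of each $\mu_k$ at $v$ vanishes on $\ker J(t_j)$ for every conjugate time $t_j\neq0$.*

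*Proof.* The zeros of $\det J$ are real, and the order of each equals $\dim\ker J$. Counted with multiplicity, they vary continuously with $v$. By Baire's theorem, for a dense set of $v$ every conjugate time has locally constant multiplicity.

Take such a $v$, and rescale a given conjugate time to $1$. Near $v$, the conjugate vectors form an analytic hypersurface $\mathcal C\subset TM$. It is transverse to the radial direction, and the multiplicity $m$ is constant on it.

We claim that $\ker d\exp$ is tangent to $\mathcal C$. For $m\ge2$ this is Warner's theorem on regular conjugate points [Wa, Theorem 3.2]. Suppose $m=1$ and the kernel is transverse to $\mathcal C$ at some point. Then $\exp_y$ has a fold there, which in suitable coordinates is $(v_1,v')\mapsto(x_1,x')=(v_1^2,v')$. On one side,
$$u=|\Theta|^{-1/2}=x_1^{-1/4}\,a(\sqrt{x_1},x')$$
with $a>0$ smooth. Hence $\Delta u/u\sim\frac5{16}g^{11}x_1^{-2}$ is unbounded. But $\Delta u/u$ is meromorphic on $T_yM$ and equals $\operatorname{Scal}/6$ near the origin, hence everywhere. This contradiction proves the claim.

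It follows that the endpoint map $v\mapsto(\gamma_v(0),\gamma_v(1))$ has constant rank on $\mathcal C$. Locally, its image is a submanifold $\Sigma\subset M\times M$ of codimension $m+1$. Its fibres $\mathcal F$ have dimension $m$ and tangent spaces $\ker J(1)$.

Put $\tilde v=\dot\gamma_v(1)$. By the first variation formula, $|v|^2/2$ is constant on each fibre. It descends to a function $S$ on $\Sigma$, and
$$(-v,\tilde v)|_{T\Sigma}=dS .$$
So the pairs $(v,\tilde v)$ with $v\in\mathcal F$ lie in an affine space of dimension $m+1$. They fill an open subset of the quadric $|v|^2=\text{const}$ in that space. After shrinking $\mathcal F$, they form a connected semialgebraic set.

By (20), both $\mu_k$ and $e^{i\mu_k}$ are semialgebraic on this set. The function $\mu\mapsto e^{i\mu}$ is not semialgebraic on any interval. Hence $\mu_k$ is constant on $\mathcal F$. ∎

**Lemma 10.** *The horizontal derivative of each $\mu_k$ vanishes on $\mathcal D$.*

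*Proof.* Let $V$ be the vertical gradient of $\mu_k$. Since $\mu_k$ is a first integral, $V$ is a Jacobi field along each geodesic in $\mathcal D$, and $-V'$ is the horizontal gradient.

For $v$ as in Lemma 9, we have $B_jV=0$ for all $j\ne0$. Then (2) gives $-t^2F'(t)V=V+t^2BV$. Comparing with (4), we get
$$R'V=0,\qquad\left(\tfrac1{20}R''+\tfrac1{15}R^2\right)V=0.$$
By continuity, these identities hold on all of $\mathcal D$.

Differentiating the first identity along the geodesic gives $\langle R''V,V\rangle=-\langle V',R'V\rangle=0$. The second then gives $RV=0$, so $V''=0$. If $V'\ne0$, then $|V(t)|\to\infty$. By Poincaré recurrence, this can happen only on a set of measure zero. So $V'=0$. ∎

**Proof of (d)⇒(e).** Since $M$ has nonnegative curvature, the Cheeger–Gromoll and de Rham theorems split its universal cover. The factors are a Euclidean space and compact simply connected manifolds with irreducible holonomy.

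The tangent bundle of each factor is a complex submanifold near the zero section, and by analyticity everywhere. So each factor has an entire tube. Each also satisfies (d), because $W$ is additive under products. We may therefore assume that $M$ is simply connected and irreducible.

If $M$ is symmetric, then (d)⇒(c)⇒(b) and Szőke's theorem show that $M$ is a group.

Suppose $M$ is not symmetric. By the Berger–Simons theorem [Si], its holonomy group is transitive on the unit sphere. For an analytic metric, the holonomy algebra is generated by iterated brackets of horizontal vector fields. So Lemma 10 shows that the $\mu_k$ are locally constant on $\mathcal D\cap SM$. By analyticity, each $f\in\mathcal R$ satisfies a single equation with constant coefficients along all unit speed geodesics.

Apply this to the functions that embed $M$. They and their derivatives along the flow span a finite-dimensional space of functions on $SM$, and the flow acts on it by $L^2$ isometries. Choose $T_k\to\infty$ along which this action tends to the identity. Then $\gamma_z(t+T_k)\to\gamma_z(t)$ in $C^1$ as a function of $z$, locally uniformly in $t$.

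Let $\Phi$ be the function attached to $\phi_0$, and let $\lambda_0$ be the lowest eigenvalue of $L$. The Jacobian of $z\mapsto\gamma_z(t)$ on $S_yM$ is $t^{n-1}|\Theta(tz)|$. So for small $\varepsilon>0$,
$$(t+T_k)^{(n-1)/2}|\Phi(z,t+T_k)|\longrightarrow t^{(n-1)/2}\Phi(z,t)>0$$
uniformly on the connected set $S_yM\times[\varepsilon,2\varepsilon]$. Since $\Phi^2$ is real for real times, $\Phi(z,t+T_k)$ has constant argument on this set when $k$ is large.

Put $b(t)=t^{(n-1)/2}j(it\sqrt{\lambda_0})$. By (12), $\pm b(t+T_k)\to b(t)$ uniformly on $[\varepsilon,2\varepsilon]$. But
$$b''+\lambda_0b=\frac{(n-1)(n-3)}{4t^2}\,b,$$
and a limit of translates to infinity satisfies $b''+\lambda_0b=0$. Hence $n=3$.

Finally, (d) implies that all local heat coefficients of $L$ after the leading one vanish. For $L=-\Delta+\operatorname{Scal}/6$, the coefficient of $t^2$ is [Gi]
$$\tfrac1{180}\big(|\mathrm{Rm}|^2-|\mathrm{Ric}|^2+\Delta\operatorname{Scal}\big).$$
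In dimension three, $|\mathrm{Rm}|^2-|\mathrm{Ric}|^2=3\,|\mathrm{Ric}-\tfrac13\operatorname{Scal}\,g|^2$. Integrating over $M$ shows that $M$ is Einstein. So $M$ has constant curvature and is symmetric, contrary to our assumption. This proves (d)⇒(e), and with it the theorem. ∎
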